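# Recollisions and the hydrodynamic limit of a massive piston in an ideal gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** A piston of mass of order $L^2$ divides a cube of side $L$ containing about $L^3$ non-interacting particles. Lebowitz, Piasecki and Sinai proposed a closed system for the limit $L\to\infty$. Chernov, Lebowitz and Sinai justified it under velocity cutoffs, on an interval where each particle meets the piston at most twice, and left longer times open. We prove the limit on every interval on which the limiting solution is regular, with any number of recollisions. The initial state of the piston must have a density, which may be concentrated on an exponentially small set. The error in the piston's position is $L^{-1+o(1)}$. The treatment of slow particles adapts the averaging of grazing singularities that An and Lee used for the Boltzmann equation.

## 1. Introduction

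### 1.1. Background and main results

The massive piston is a basic mechanical model for two gases in contact through a movable wall. The particles have unit mass and collide elastically with the piston and the container, but not with each other. Only the motion normal to the piston matters. After space and time are divided by $L$, the particles move freely in $[0,1]$ and are reflected at $0$ and $1$. Put
$$N=L^3,\qquad M=mL^2,$$
with $m>0$ fixed. The piston has mass $M$, position $X$ and velocity $W$. A collision with a particle of velocity $v$ produces
$$W'=W+\frac{2(v-W)}{M+1},\qquad v'=W+W'-v. \tag{1.1}$$

Lebowitz, Piasecki and Sinai [LPS] formally derived the following limit. Let $Y(t)$ be the limiting position, $U=Y'$, and let $f_-$, $f_+$ be the densities to the left and right of $Y$. Then
$$\partial_tf_\pm+v\,\partial_xf_\pm=0, \tag{1.2}$$
$$f_-(t,0,v)=f_-(t,0,-v),\quad f_+(t,1,v)=f_+(t,1,-v),\quad f_\pm(t,Y,v)=f_\pm(t,Y,2U-v), \tag{1.3}$$
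$$\int_{v>U}(v-U)^2f_-(t,Y,v)\,dv=\int_{v<U}(v-U)^2f_+(t,Y,v)\,dv. \tag{1.4}$$
The piston's inertia has disappeared, because $M/N\to0$. Its velocity relaxes in a time of order $1/L$, so the force must be controlled on that scale. Weak convergence of the gas does not provide this control.

The piston problem appears in Lieb's list of open problems [Li]. With a fixed number of particles, it was treated by averaging methods in [NS, W]. Heavy bodies in an infinite ideal gas were studied in [H, DGL], in a limit where recollisions are negligible.

For the present scaling, the strongest result we know is due to Chernov, Lebowitz and Sinai [CLS1, CLS2]. They take piecewise $C^1$ data close to equilibrium and supported in $v_{\min}\le|v|\le v_{\max}$. They prove convergence for $t\le2/v_{\max}$, an interval with at most one recollision per particle. Their error is $L^{-1}\log L$ before recollisions start and $L^{-1/7}$ afterwards. The obstacle is that reflected particles are no longer Poisson distributed. They leave longer times open, and they expect that slow particles can be admitted. Later times were studied numerically in [CL], and the stability of (1.2)–(1.4) in [CCL].

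Our aim is to remove the restriction on the number of collisions. We first specify the solutions and the initial states.

**Definition 1.1** (regular solution). A nonnegative solution of (1.2)–(1.4) on $[0,T]$ is *regular* if the following hold for some $d\in(0,\frac14)$ and $C>0$.

* **(R1)** $U$ is Lipschitz, $2d\le Y\le1-2d$, and both sides of (1.4) are at least $d$.
* **(R2)** $f_-$ extends to $0\le x\le Y+d$, and $f_+$ to $Y-d\le x\le1$, as solutions of (1.2). There $\sqrt{f_\pm}$ is Lipschitz and
$$\sqrt{f_\pm}+|\nabla_{x,v}\sqrt{f_\pm}|\le Ce^{-dv^2},\qquad |\nabla_{x,v}f_\pm|\le e^{C|v|}f_\pm\ \text{ for }|v|\ge C.$$
* **(R3)** On $\{|x-Y|\le d,\ |v-U|\le d\}$, each of $f_\pm$ either vanishes identically, or is at least $d$ and has a $v$-derivative that is $C$-Lipschitz in $(x,v)$.

**Definition 1.2** (initial state). The pair $(X(0),W(0))$ has a density bounded by $e^L$ and lies within distance $1/L$ of $(Y(0),U(0))$. Given this pair, the particles form a Poisson process with intensity $Nf_-(0,x,v)$ on $x<X(0)$ and $Nf_+(0,x,v)$ on $x>X(0)$.

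All randomness is in the initial state. If a chamber is empty, we let the piston reflect at the corresponding wall.

**Lemma 1.3** (Liouville theorem). *For fixed particle numbers and almost every initial state, the motion exists for all time. Collisions occur one at a time and do not accumulate. The flow preserves Lebesgue measure.*

*Proof.* Replacing $X$ by $\sqrt M X$ gives a billiard in a bounded convex polyhedron. See [CFS, Chapter 6]. ∎

**Theorem 1.4.** *Let $(Y,f_\pm)$ be a regular solution on $[0,T]$, and let $\eta,p>0$. For all sufficiently large $L$ and every initial law as in Definition 1.2, with probability at least $1-L^{-p}$,*
$$\sup_{[0,T]}|X-Y|+\|W-U\|_{L^2(0,T)}\le L^{-1+\eta},\qquad \sup_{[0,T]}|W-U|\le L^{-\frac12+\eta}. \tag{1.5}$$
*For each $t\in[0,T]$ and each Borel function $|\varphi|\le1$, with probability at least $1-L^{-p}$,*
$$\Big|\frac1N\sum_i\varphi(x_i(t),v_i(t))-\iint_{x<Y(t)}\varphi f_-(t)-\iint_{x>Y(t)}\varphi f_+(t)\Big|\le L^{-1+\eta}. \tag{1.6}$$

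The next theorem supplies regular solutions on arbitrarily long intervals.

**Theorem 1.5.** *Let $Y_0\in(0,1)$ and $0<v_*<v^*$. Let $\pi_\pm(v)\ge0$ be even, constant for $|v|\le v_*$ and zero for $|v|\ge v^*$. Assume that $\sqrt{\pi_\pm}$ is Lipschitz and $\int v^2\pi_-=\int v^2\pi_+>0$. For every $T$ there is $\epsilon>0$ with the following property. Suppose that*

* *$\sqrt{f_{0,\pm}}$ is Lipschitz and $|f_{0,\pm}-\pi_\pm|\le\epsilon$;*
* *$f_{0,\pm}=\pi_\pm$ for $|v|\le v_*$ and for $|v|\ge v^*$;*
* *(1.3)–(1.4) hold at $t=0$, with $Y(0)=Y_0$ and some $U(0)$.*

*Then a regular solution with these data exists on $[0,T]$. Hence Theorem 1.4 applies to it.*

**Remark 1.6.** If $\pi_\pm$ vanishes near $0$, Theorem 1.5 is the cutoff setting of [CLS1, CLS2], now with arbitrary $T$. If it does not, slow particles have positive density and may strike the piston many times in quick succession. Two Maxwellians with equal pressures and different temperatures form a stationary regular solution, so Theorem 1.4 also covers this case, which has neither cutoff. The scale $L^{-1}\simeq M^{-1/2}$ in (1.5) is the thermal speed of the piston.

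**Remark 1.7.** Two of our hypotheses are stronger than those of [CLS1, CLS2]. First, they allow jumps in the density, while we require $\sqrt{f_\pm}$ to be Lipschitz. Second, they prescribe $(X(0),W(0))$ exactly. Our theorem implies (1.5) for all exactly prescribed states in the $1/L$-neighborhood, except for a set of area less than $e^{-L}$. Indeed, the uniform law on a larger exceptional set would contradict it. We do not show that a particular state lies outside this set.

**Remark 1.8.** The graph of $Y$ is a specular boundary in the $(t,x)$ plane. Where $U'\neq0$, it is convex for one gas and concave for the other. For general smooth data with slow particles, [KL, AL] suggest only Hölder regularity near $v=U$. Such solutions are not covered here.

### 1.2. Preliminaries

From now on $L$ is large. Implicit constants depend only on $m$, $T$ and the regular solution.

**Lemma 1.9.** *Consider a finite marked point process whose compensator $\Lambda$ is continuous in time. Let $\psi$ be bounded and predictable, and let sums run over the points up to time $t$.*

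1. *The process $\mathcal E(t)=\exp\big(\sum\psi-\int(e^\psi-1)\,d\Lambda\big)$ is a nonnegative supermartingale. In particular $\mathbb E(\sup_t\mathcal E)^{1/2}\le2$.*
2. *Let $\mathcal M=\sum\psi-\int\psi\,d\Lambda$. If $|\psi|\le b$ and $\int_{(r,r']}\psi^2d\Lambda\le B$, then*
$$\mathbb P\Big(\sup_{[r,r']}|\mathcal M-\mathcal M(r)|>z\ \Big|\ \mathcal F_r\Big)\le2\exp\Big(-\frac{z^2}{2B+2bz}\Big).$$

*Proof.* These are the exponential formula, combined with the maximal inequality, and Bernstein's inequality for martingales. See [B, vdG]. ∎

**Definition 1.10** (scales). Fix $c_0\in(0,d/4]$ with $c_0\operatorname{Lip}(U)\le\frac14$. Set
$$\ell=\log L,\quad \delta=\ell^{-1/3},\quad V=\ell^{3/4},\quad u_j=2^{-j}\delta,\quad h_j=c_0u_j\quad(j\ge0).$$
Choose $J$ so that $\lambda:=u_J\in(\frac12L^{-9/20},L^{-9/20}]$. Among the numbers $h_j$, let $h_*$ be the one in $(\frac1{2\ell},\frac1\ell]$ and $\kappa$ the one in $(\frac1{2L},\frac1L]$.

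For $j\in\{*,0,\dots,J\}$, a *$j$-slab* is an interval $(kh_j,(k+1)h_j]\cap[0,T]$ with $k\ge0$ an integer. *Windows* are defined in the same way with $\kappa$. Every slab is a union of windows. We write $t_n=nh_0$ and call $I_n=(t_n,t_{n+1}]\cap[0,T]$ the *$n$-th step*.

**Definition 1.11** (classes of collisions). For a collision with incoming velocity $v$, put $u=v-U(t)$ on the left and $u=U(t)-v$ on the right. Define
$$\mathcal C_*=\{u>\delta,\ \delta^{-1}<|v|\le V\},\qquad \mathcal C_0=\{u>\delta,\ |v|\le\delta^{-1}\},$$
$$\mathcal C_j=\{u_j<u\le2u_j\}\quad(1\le j\le J),\qquad \mathcal G=\{u\le\lambda\}.$$
Collisions in $\mathcal G$ are called *grazing*. We write $\sum^j$ for a sum over collisions in $\mathcal C_j$. Put
$$g_\pm=f_\pm+L^{-3},\qquad d\Lambda_j=N\,|v-W|\,g_\pm(t,X(t),v)\,\mathbf 1_{\mathcal C_j}\,dv\,dt. \tag{1.7}$$
Integrals against $\Lambda_j$ include a sum over the two sides. In quantities attached to a collision, the piston variables take their values just before it.

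**Definition 1.12** (nonlocal quantities). Let
$$y=X-Y,\qquad w=W-U,\qquad \omega=|y|+|w|+L^{-1}.$$
With $v'$ given by (1.1), set
$$\xi=\log\frac{g_\pm(t,X,v)}{g_\pm(t,X,v')},\qquad Z(t)=N\iint_{x<X(t)}f_-(t)+N\iint_{x>X(t)}f_+(t),$$
$$S(t)=Z(t)-Z(0)+\sum_{\text{piston collisions in }(0,t]}\xi. \tag{1.8}$$
Define
$$\tau=T\wedge\inf\{t:\ \omega(t)>\lambda/8\ \text{ or }\ S(t)>L^{21/20}\}.$$
For a window $K$ beginning before $\tau$, let $\omega_K$ be the supremum of $\omega$ on $\overline K\cap[0,\tau]$. For other windows put $\omega_K=0$. Finally,
$$\mathfrak D_n=M\sum_{K\subset(0,t_n]}\omega_K^2,\qquad \mathfrak S_n=\sup_{0\le t\le t_n\wedge\tau}S(t).$$

Since $N\kappa\simeq M$, for $n\ge1$ we have
$$N\int_0^{t_n\wedge\tau}\omega^2dt+M\sup_{[0,t_n\wedge\tau]}\omega^2\lesssim\mathfrak D_n. \tag{1.9}$$

Let $E$ be the event that all initial speeds are at most $\ell^{2/3}$. By (R2),
$$\mathbb P(E^c)\lesssim Ne^{-d\ell^{4/3}}. \tag{1.10}$$

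### 1.3. Scheme of proof and organization of the paper

#### 1.3.1. Nonlocal to local iteration

An and Lee [AL], following Kim and Lee [KL], do not close an estimate on pointwise difference quotients, which are singular at grazing. They close it on velocity integrals, where the singularity is integrable. They then recover a pointwise bound with half the exponent. Our estimates for $\mathfrak D_n$ and $\mathfrak S_n$ resemble this scheme, and we adapt their velocity averaging to treat slow particles.

By Liouville's theorem, the gas at time $s$ may be treated as a new Poisson process at the exponential cost $S(s)+O(L)$. This is a pathwise form of the relative entropy method [Y, OVY]. In a Poisson gas the first collisions have an explicit compensator, which is also the basis of the approximations in [H, DGL].

A particle of relative speed $u$ may return after a time of order $u$. The comparison must therefore be restarted about $1/u$ times per unit time. This is our grazing singularity. Collisions of speed about $u$ contribute a variance of order $u^4$ to the force, so the singularity is summable over velocities. We obtain
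$$\mathfrak D_{n+1}\lesssim\mathfrak D_n+\mathfrak S_n+L+\delta^4\mathfrak S_{n+1},\qquad \mathfrak S_{n+1}\lesssim\ell\,(\mathfrak S_n+L+\mathfrak D_{n+1}).$$
It follows that both quantities are at most $L^{1+o(1)}$. By (1.9), the error is at most $L^{-1+o(1)}$ in mean square and $L^{-1/2+o(1)}$ pointwise. The pointwise bound confines all uncontrolled recollisions to $\mathcal G$.

#### 1.3.2. Contents of the sections

Section 2 contains deterministic facts about trajectories. Section 3 compares the gas with Poisson processes. Section 4 treats the classes $\mathcal C_j$, and Section 5 treats $\mathcal G$. The iteration is closed in Section 6. Theorem 1.5 is proved in Section 7 and Theorem 1.4 in Section 8.

## 2. Trajectory analysis

**Lemma 2.1.** *On $E$, if $\omega\le\lambda/8$ on $[0,t)$, then all particle speeds are at most $V$ on $[0,t]$.*

*Proof.* We have $d\le X\le1-d$ and $|W|\le C_1$ for a constant $C_1$. By (1.1), a collision increases a speed by at most $2C_1$. A particle leaving the piston with speed $a>C_1$ must reach a wall before returning, which takes time at least $d/a$. Its next collision increases the logarithm of its speed by at most $2C_1/a$, hence by at most $2C_1/d$ times the elapsed time. Thus $1+|v(t)|\lesssim1+|v(0)|\lesssim\ell^{2/3}$. ∎

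**Lemma 2.2.** *Let $0<t-s\le h_j$ and $\omega\le\lambda/8$ on $[s,t)$. If $v$ belongs to $\mathcal C_j$ at time $t$, then the segment $X(t)-v(t-r)$, $s\le r<t$, meets neither the piston nor a wall.*

*Proof.* Consider the left side. For $s\le r<t$,
$$v-W(r)\ge u-\operatorname{Lip}(U)h_j-\lambda/8>0.$$
Indeed, $u>u_j\ge\lambda$ for $0\le j\le J$, while $u>\delta$ and $h_*\le h_0$ for $j=*$. Integrating shows that the segment lies strictly to the left of the piston. Its length is at most $|v|h_j\le d/4$, so it does not reach the wall. The right side is symmetric. ∎

**Lemma 2.3.** *Assume $E$, and let $I$ be a $J$-slab beginning at $s<\tau$. A particle with a grazing collision in $I\cap[0,\tau]$ satisfies*
$$|v(s)-U(s)|\le2\lambda,\qquad |x(s)-X(s)|\le\lambda^2. \tag{2.1}$$
*The sum of $|v-v'|$ over all its collisions in $I\cap[0,\tau]$ is at most $5\lambda$.*

*Proof.* On this interval $|W-U(s)|\le\lambda/2$, since a possible jump of $W$ at $\tau$ is $O(V/M)$. The particle does not touch a wall, because $Vh_J<d$. At a grazing collision $-\lambda/8\le u\le\lambda$, so the incoming velocity is within $2\lambda$ of $U(s)$.

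Between two successive collisions, the particle's velocity equals the time average of $W$. It is therefore within $\lambda/2$ of $U(s)$. If there are at least two collisions, (1.1) shows that the first incoming velocity is within $3\lambda/2$ of $U(s)$. This proves the first bound in all cases. The second follows from $|x(s)-X(s)|\le\frac52\lambda h_J$.

Every incoming velocity is thus within $2\lambda$ of $U(s)$, and every outgoing one is within $3\lambda$. All jumps $v'-v$ have the same sign, determined by the side. Their absolute values therefore sum to at most $5\lambda$. ∎

## 3. Comparison with Poisson processes

For $s\in[0,T]$, let $\mathbb Q_s$ be the following law of states. The pair $(X,W)$ is uniform on $\{|X-Y(s)|\le d,\ |W-U(s)|\le d\}$. Given this pair, the particles are Poisson with intensity
$$N\big(f_\pm(s,x,v)+L^{-3}\mathbf 1_{|v|\le V}\big)$$
on the respective sides of $X$. We write $\mathbf z(s)$ for the state of the actual system.

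**Lemma 3.1.** *Let $\Phi\ge0$ be a measurable function of the state with $\int\Phi\,d\mathbb Q_s\le1$. Put $E_s=E\cap\{\omega\le\lambda/8\text{ on }[0,s]\}$. Then*
$$\mathbb P\big(E_s\cap\{\log\Phi(\mathbf z(s))>S(s)+3L\}\big)\le e^{-L}.$$

*Proof.* On states with $n_-$ left and $n_+$ right particles, take as reference Lebesgue measure divided by $n_-!\,n_+!$. Write $z_i=(x_i,v_i)$ and omit the side. The initial density $\rho_0$ satisfies
$$\rho_0(\mathbf z(0))\le e^{L-Z(0)}\prod_iNg(0,z_i(0)).$$
On $E_s$, Lemma 2.1 shows that the density $q_s$ of $\mathbb Q_s$ satisfies
$$q_s(\mathbf z(s))=(4d^2)^{-1}e^{-Z(s)-2V}\prod_iNg(s,z_i(s)).$$
The value of $g$ along a particle path does not change in free flight or at a wall. At a piston collision it is multiplied by $e^{-\xi}$. By (1.8),
$$e^{-S(s)}\rho_0(\mathbf z(0))\le e^{2L}q_s(\mathbf z(s))\qquad\text{on }E_s.$$
Lemma 1.3 gives $\mathbb E[\mathbf 1_{E_s}e^{-S(s)}\Phi(\mathbf z(s))]\le e^{2L}$. Markov's inequality finishes the proof. ∎

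Since the motion is deterministic, $\Phi$ may be any functional of the trajectory after time $s$.

**Lemma 3.2.** *Start the system at time $s$ with law $\mathbb Q_s$, and put $\sigma=\inf\{t\ge s:\omega(t)>\lambda/8\}$. Use the filtration generated by $(X(s),W(s))$ and by the time, side and incoming velocity of each particle's first collision with the piston after $s$. Then $(X,W)$ is adapted. On $(s,(s+h_j)\wedge\sigma\wedge T]$, the collisions in $\mathcal C_j$ are first collisions, and their compensator is $\Lambda_j$.*

*Proof.* Let $T_0=s$, and let $T_1<T_2<\cdots$ be the times of first collisions. The first $k$ marks determine the initial states of the corresponding $k$ particles. Run the system with only these particles, and call its piston path $X^k$. It agrees with $X$ up to $T_{k+1}$, recollisions included. This proves adaptedness.

For a point $z$ of the one-particle phase space at time $s$, let $r_k(z)$ be the first time its free orbit, reflected at the walls, meets $X^k$. We claim that, given the first $k$ marks, the other particles are Poisson with the original intensity restricted to $\{r_k>T_k\}$.

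This holds for $k=0$. If it holds for $k$, then $T_{k+1}$ is the least value of $r_k$ on that process, and the finite level sets of $r_k$ are null. Conditioning on the minimizing point leaves a Poisson process on $\{r_k>T_{k+1}\}=\{r_{k+1}>T_{k+1}\}$. This proves the claim.

Hence, on $(T_k,T_{k+1}]$, the compensator of the first collisions is the image of the intensity under the map from $z$ to its hitting time and mark. By Lemma 2.2, every collision in $\mathcal C_j$ in the stated interval is a first collision. Moreover, every $(t,v)$ in this class has the single preimage
$$z=(X(t)-v(t-s),v).$$
The Jacobian is $|v-W|$. The intensity at $z$ is $Ng_\pm(s,z)=Ng_\pm(t,X(t),v)$. This gives (1.7). ∎

## 4. Difference estimates and singularity averaging for $\mathcal C_j$

### 4.1. Differences across a collision

**Lemma 4.1.** *Let $\omega\le\lambda/8$ and $|v|\le V$. Evaluate $f$ and $g$ at $(t,X)$, on either side. There is $c>0$ such that*
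$$|\xi|\lesssim\ell,\qquad g(v)\xi^2\lesssim\ell^2\omega^2e^{-cv^2},\qquad g(v)\xi\le f(v)-f(v')+C\ell\omega^2e^{-cv^2}. \tag{4.1}$$
*In addition,*
$$|\xi|\lesssim\omega|v-v'|\ \text{ if }|v-U|\le\delta,\qquad |\xi|\lesssim\omega e^{C|v|}\ \text{ if }|v|\ge\delta^{-1}. \tag{4.2}$$

*Proof.* By (1.1), $v'=2U-v+O(\omega)$. Move from $(X,v)$ to $(Y,v)$, apply (1.3), and move from $(Y,2U-v)$ to $(X,v')$. The first bound in (R2) gives
$$|\sqrt{g(v)}-\sqrt{g(v')}|\le|\sqrt{f(v)}-\sqrt{f(v')}|\lesssim\omega e^{-cv^2}.$$
For $a,b\in[L^{-3},C]$ we have $|\log(a/b)|\lesssim\ell$ and
$$a\log^2\frac ab\lesssim\ell^2(\sqrt a-\sqrt b)^2,\qquad a\log\frac ab-a+b\lesssim\ell(\sqrt a-\sqrt b)^2.$$
These follow from Taylor's formula if $\frac12\le a/b\le2$, and from $(\sqrt a-\sqrt b)^2\simeq\max(a,b)$ otherwise. This proves (4.1). The same path and the second bound in (R2) give the second estimate in (4.2).

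For the first estimate in (4.2), use (R3). If $f$ vanishes there, then $\xi=0$. Otherwise $H=\partial_v\log g$ is Lipschitz in $(x,v)$, uniformly in $L$, and
$$\xi=\int_{v'}^vH(t,Y,r)\,dr+O(|y||v-v'|).$$
The function $H(t,Y,\cdot)$ is odd about $U$, so its integral over an interval centered at $U$ vanishes. The interval above is centered at $(W+W')/2=U+O(\omega)$. The integral is therefore $O(\omega|v-v'|)$. ∎

### 4.2. Estimates on one slab

Define the compensated impulse
$$\mathcal M_j(t)=\sum\nolimits^j_{(0,t]}2(v-W)-\int_{(0,t]}2(v-W)\,d\Lambda_j.$$
For a window $K$ beginning at $r<\tau$, let
$$m_{j,K}=\sup_{t\in K,\ t\le\tau}|\mathcal M_j(t)-\mathcal M_j(r)|.$$
Put $m_{j,K}=0$ for the other windows. Set
$$(a_*,\theta_*)=(\ell^{-2},\ell^2),\qquad(a_0,\theta_0)=(1,\ell^{-1}),\qquad(a_j,\theta_j)=(u_j^2,u_j^{-2})\quad(1\le j\le J).$$

**Lemma 4.2.** *Let $I$ be a $j$-slab beginning at $s$. On $E\cap\{s<\tau\}$, outside an event of probability at most $2e^{-L}$,*
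$$\sum_{K\subset I}m_{j,K}^2\lesssim Ma_j^2\,(S(s)_++L), \tag{4.3}$$
*and, for every $t\in I$ with $t\le\tau$,*
$$\sum\nolimits^j_{(s,t]}\xi-\int_{(s,t]}\xi\,d\Lambda_j\le C\theta_j^{-1}(S(s)_++L)+C\theta_j\int_{(s,t]}\xi^2d\Lambda_j. \tag{4.4}$$

*Proof.* Work first under $\mathbb Q_s$, and stop the increments at the time $\sigma$ of Lemma 3.2 instead of $\tau$. For the actual system $\sigma\ge\tau$ on $\{s<\tau\}$, so this suffices.

On a window, the predictable quadratic variation of $\mathcal M_j$ is at most
$$CN\kappa\sup\int_{\mathcal C_j}|v-W|^3g\,dv\lesssim Ma_j^2.$$
For $j=*$ we used that the integral is $O(e^{-c\ell^{2/3}}+L^{-3}V^4)$. The jumps are $O(b_j)$, where $b_j=u_j$ for $1\le j\le J$ and $b_0=b_*=V$. In all cases $a_j/b_j\ge\lambda$.

By Lemma 1.9(2), the variable
$$\zeta_K=\min\Big\{\frac{m_{j,K}^2}{Ma_j^2},\ M\lambda^2\Big\}$$
exceeds $z$ with conditional probability at most $2e^{-cz}$, given the past at the beginning of $K$. For a small constant $c'>0$, the conditional mean of $e^{c'\zeta_K}$ is at most $e$. A slab contains at most $L$ windows, so
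$$\Phi=\exp\Big(c'\sum_{K\subset I}\zeta_K-L\Big)$$
has $\mathbb Q_s$-mean at most one. Lemma 3.1 gives $\sum\zeta_K\lesssim S(s)_++L$. For $s<\tau$ this is $O(L^{21/20})$, whereas $M\lambda^2\simeq L^{11/10}$. No $\zeta_K$ reaches its truncation level, and (4.3) follows.

Next, Lemma 4.1 gives $|\theta_j\xi|\lesssim1$ on $\mathcal C_j$. The respective bounds are $C$ for $j=0$, $C\omega/u_j$ for $1\le j\le J$, and $C\ell^2\lambda e^{CV}$ for $j=*$. Let $\mathcal E$ be the supermartingale of Lemma 1.9(1) with $\psi=\theta_j\xi$, and apply Lemma 3.1 to $\Phi=\frac12(\sup\mathcal E)^{1/2}$. Since $e^{\theta_j\xi}-1\le\theta_j\xi+C\theta_j^2\xi^2$, we obtain (4.4). ∎

### 4.3. Averaging the grazing singularity

Put $m_K=\sum_jm_{j,K}$, where $j$ runs over $\{*,0,\dots,J\}$.

**Lemma 4.3.** *Assume $E$, and suppose (4.3)–(4.4) hold for all slabs beginning before $\tau$. Then*
$$\frac1M\sum_{K\subset I_n}m_K^2\lesssim\mathfrak S_n+L+\delta^4\mathfrak S_{n+1}. \tag{4.5}$$
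*For $t\in I_n$ with $t\le\tau$,*
$$\sum_j\Big(\sum\nolimits^j_{(t_n,t]}\xi-\int_{(t_n,t]}\xi\,d\Lambda_j\Big)\le C\ell(\mathfrak S_n+L+\mathfrak D_{n+1})+C\delta^2\mathfrak S_{n+1}. \tag{4.6}$$

*Proof.* The step is a single $0$-slab, so class $0$ involves only $S(t_n)\le\mathfrak S_n$. For any other class the step contains at most $h_0/h_j$ slabs, and $S(s)\le\mathfrak S_{n+1}$ at their starting points. Here $h_0/h_j=\delta/u_j$ for $1\le j\le J$, and $h_0/h_*\le\delta\ell$. The singular factor $1/u_j$ is summable against both weights:
$$\sum_{j\ne0}a_j\Big(\frac{h_0}{h_j}\Big)^{1/2}\le\ell^{-3/2}+\delta^{1/2}\sum_{j\ge1}u_j^{3/2}\lesssim\delta^2,$$
$$\sum_{j\neq0}\theta_j^{-1}\frac{h_0}{h_j}\le\frac\delta\ell+\delta\sum_{j\ge1}u_j\lesssim\delta^2.$$
The first bound, (4.3) and Minkowski's inequality give (4.5).

By Lemma 4.1, $\theta_j\int\xi^2d\Lambda_j$ is at most $CN\int\omega^2dt$ times the following factor: $\ell$ for $j=0$, $u_j^2$ for $1\le j\le J$, and $\ell^4e^{-c\ell^{2/3}}$ for $j=*$. These factors sum to $O(\ell)$. Now (4.4), (1.9) and the second bound give (4.6). ∎

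## 5. Estimates for $\mathcal G$

For an interval $I$, let $\mathcal J(I)$ be the sum of $|v-v'|$ over the grazing collisions in $I\cap[0,\tau]$.

**Lemma 5.1.** *On $E$, outside an event of probability at most $Le^{-L}$,*
$$\frac1M\sum_K\mathcal J(K)^2\lesssim L, \tag{5.1}$$
*where the sum runs over all windows.*

*Proof.* Let $I$ be a $J$-slab beginning at $s$, and let $n_I$ count the particles satisfying (2.1). Under $\mathbb Q_s$, given $X$, it is Poisson with mean $O(N\lambda^3)$. Thus $\exp(n_I-CN\lambda^3)$ has mean at most one. By Lemma 3.1, outside an event of probability $e^{-L}$, we have on $E\cap\{s<\tau\}$
$$n_I\lesssim N\lambda^3+L^{21/20}\lesssim N\lambda^3,$$
because $N\lambda^3\simeq L^{33/20}$. Lemma 2.3 gives $\mathcal J(I)\lesssim N\lambda^4$.

There are $O(\lambda^{-1})$ such slabs, hence fewer than $L$. Therefore
$$\frac1M\sum_K\mathcal J(K)^2\le\frac1M\sum_I\mathcal J(I)^2\lesssim\frac{N^2\lambda^7}{M}\lesssim L^{17/20}.\qquad∎$$

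## 6. $\mathfrak D$ and $\mathfrak S$ estimates

The total number of slabs of all classes is $O(\lambda^{-1})$. Let $E'\subset E$ be the event on which (5.1) holds and (4.3)–(4.4) hold for every slab beginning before $\tau$. Then
$$\mathbb P(E\setminus E')\lesssim Le^{-L}. \tag{6.1}$$
In this section we work on $E'$. We may assume $t_n<\tau$, since $\mathfrak D_n$ and $\mathfrak S_n$ do not change afterwards.

### 6.1. The piston

**Lemma 6.1.** *We have $\mathfrak D_{n+1}\lesssim\mathfrak D_n+\mathfrak S_n+L+\delta^4\mathfrak S_{n+1}$.*

*Proof.* Define the mean force
$$F(t,x,W)=2\int_{v>W}(v-W)^2f_-(t,x,v)\,dv-2\int_{v<W}(v-W)^2f_+(t,x,v)\,dv. \tag{6.2}$$
It vanishes at $(t,Y,U)$, is Lipschitz in $x$, and satisfies
$$-\partial_WF=4\int(v-W)_+f_-\,dv+4\int(W-v)_+f_+\,dv.$$
At $(t,Y,U)$, (R1) and the Cauchy–Schwarz inequality give
$$d^2\le\int(v-U)_+f_-\,dv\int(v-U)_+^3f_-\,dv.$$
By (R2), $-\partial_WF$ is therefore bounded above and below by positive constants near this point.

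For $t<\tau$, the compensators of the impulses sum to
$$N\big[F(t,X,W)+O(\lambda^3+L^{-3}V^3+e^{-cV^2})\big]dt=N\big[F(t,X,W)+O(L^{-1})\big]dt.$$
The three errors come from the range $u\le\lambda$, from $g-f$, and from $|v|>V$. Since $N/(M+1)\simeq L$ and $U'$ is bounded, (1.1) yields
$$dw=-L\alpha(t)w\,dt+dB,\qquad \alpha\simeq1.$$
On each window $K$, up to time $\tau$, the oscillation of $B$ is at most
$$\beta_K=C\Big(\frac{m_K+\mathcal J(K)}M+\sup_{K\cap[0,\tau]}|y|+\frac1L\Big).$$

Let $K=(r,r']$. The integrating factor is monotone and at most one. Variation of constants and integration by parts give
$$\sup_{\overline K\cap[0,\tau]}|w|\le|w(r)|+2\beta_K,\qquad |w(r')|\le e^{-c}|w(r)|+2\beta_K\quad\text{if }r'<\tau.$$
Here we used $L\kappa\simeq1$. Young's inequality for convolution with a geometric sequence now gives
$$\mathfrak D_{n+1}-\mathfrak D_n\lesssim Mw(t_n)^2+M\sum_{K\subset I_n}\beta_K^2,$$
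where only windows beginning before $\tau$ are counted.

We have $Mw(t_n)^2\lesssim\mathfrak D_n+1$. Since $y'=w$, (1.9) gives $y^2\lesssim L^{-2}+\mathfrak D_{n+1}/N$ on the step. The step has $O(L\delta)$ windows, so the last two terms of $\beta_K$ contribute at most $C\delta(L+\mathfrak D_{n+1})$. We absorb $C\delta\mathfrak D_{n+1}$ on the left and apply (4.5) and (5.1). ∎

### 6.2. The cost of comparison

**Lemma 6.2.** *We have $\mathfrak S_{n+1}\lesssim\ell(\mathfrak S_n+L+\mathfrak D_{n+1})$.*

*Proof.* We first show that the mean of the jumps $\xi$ cancels $Z'$ to first order. By (1.2) and the wall conditions,
$$Z'=-N\int(v-W)f_-(t,X,v)\,dv-N\int(W-v)f_+(t,X,v)\,dv. \tag{6.3}$$
By (1.1) and (R2), $f(v')=f(2W-v)+O(M^{-1}e^{-cv^2})$ for $|v|\le V$. On the left side, (4.1) therefore gives
$$\begin{aligned}
\int_W^V(v-W)g_-\xi\,dv&\le\int_W^\infty(v-W)\big[f_-(v)-f_-(2W-v)\big]dv+C\ell\omega^2+\frac CM\\
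&=\int_{\mathbb R}(v-W)f_-(v)\,dv+C\ell\omega^2+\frac CM.
\end{aligned}$$
The right side is symmetric. After multiplication by $N$, the two main terms cancel (6.3).

The measures $\Lambda_j$ omit the range $u\le\lambda$. By (4.2), this range contributes $O(\lambda^3\omega)$ to the integral on the left. Both $\lambda^3\omega$ and $M^{-1}$ are $O(\omega^2)$. Hence, for $t\in I_n$ with $t\le\tau$,
$$Z(t)-Z(t_n)+\sum_j\int_{(t_n,t]}\xi\,d\Lambda_j\le C\ell N\int_{t_n}^t\omega^2\lesssim\ell\,\mathfrak D_{n+1}. \tag{6.4}$$

For the grazing collisions in $I_n\cap[0,\tau]$, (4.2) and (5.1) give
$$\sum_{\mathcal G}|\xi|\lesssim\sum_{K\subset I_n}\omega_K\mathcal J(K)\le\mathfrak D_{n+1}+\frac1M\sum_K\mathcal J(K)^2\lesssim\mathfrak D_{n+1}+L. \tag{6.5}$$
By Lemma 2.1, the classes $\mathcal C_j$ and $\mathcal G$ contain all collisions up to $\tau$. Adding (4.6), (6.4) and (6.5) bounds $S(t)-S(t_n)$. We take the supremum in $t$ and absorb $C\delta^2\mathfrak S_{n+1}$. ∎

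### 6.3. Uniform estimates

**Proposition 6.3.** *On $E'$ we have $\tau=T$, and $\mathfrak D_n+\mathfrak S_n\le Le^{\sqrt\ell}$ for all $n$.*

*Proof.* Insert Lemma 6.1 into Lemma 6.2. The coefficient of $\mathfrak S_{n+1}$ on the right is $C\ell\delta^4=C\ell^{-1/3}$, so this term can be absorbed. Thus $A_n=L+\mathfrak D_n+\mathfrak S_n$ satisfies
$$A_0=L,\qquad A_{n+1}\le C\ell A_n.$$
There are $O(\ell^{1/3})$ steps. Consequently
$$A_n\le L\exp(C\ell^{1/3}\log\ell)\le Le^{\sqrt\ell}.$$
By (1.9), $\omega(\tau)\lesssim L^{-1/2}e^{\sqrt\ell/2}$, which is strictly less than $\lambda/8$. Also $S(\tau)<L^{21/20}$. Both $\omega$ and $S$ are right continuous, so $\tau<T$ is impossible. ∎

## 7. Regular solutions near equilibrium

*Proof of Theorem 1.5.* Let $c_\pm$ be the value of $\pi_\pm$ near $0$. Fix $h>0$ with $(v^*+2)h<\frac14\min(Y_0,1-Y_0)$. We construct the solution on successive intervals of length $h$.

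Suppose that at time $s=nh$ the functions $\sqrt{f_\pm}$ are Lipschitz and (1.3)–(1.4) hold. Suppose also that, for a small $\epsilon_n$,
$$|Y-Y_0|\le\epsilon_n,\qquad |f_\pm-\pi_\pm|\le\epsilon_n,$$
$$f_\pm=c_\pm\ \text{ for }|v|\le v_*-\epsilon_n,\qquad f_\pm=0\ \text{ for }|v|\ge v^*+\epsilon_n.$$
This is true for $n=0$ with $\epsilon_0=\epsilon$.

*The piston.* Extend $f_-(s)$ to $x>Y(s)$ as a constant in $x$, and then to $x<0$ by $f_-(s,-x,v)=f_-(s,x,-v)$. Let $\tilde f_-$ be its free evolution on the line. Define $\tilde f_+$ symmetrically. Both have Lipschitz square roots.

Form the force (6.2) with $\tilde f_\pm$. It is Lipschitz in $(t,x)$ and nonincreasing in $W$. It is $O(\epsilon_n)$ at $W=0$, and its $W$-derivative is at most $-c$ for small $W$. It therefore has a unique zero $\mathcal U(t,x)$, which is Lipschitz and $O(\epsilon_n)$. Solve $Y'=\mathcal U(t,Y)$ on $[s,s+h]$. Then $U=Y'$ is Lipschitz, and it agrees with its previous value at $s$ by (1.4).

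*The gas.* Let $0\le x\le Y(t)$. If $v\le-v_*/4$ and the backward line through $(t,x)$ with velocity $v$ meets the piston at a time $r\in[s,t]$, put
$$f_-(t,x,v)=\tilde f_-(r,Y(r),2U(r)-v).$$
Otherwise put $f_-=\tilde f_-$. Define $f_+$ symmetrically.

The intersection is transversal, so $r$ is unique and Lipschitz in $(t,x,v)$. The two formulas agree when $r=s$, by (1.3). Both equal $c_-$ when $|v|\le v_*/2$. Thus $\sqrt{f_-}$ is Lipschitz and (1.2) holds.

Lines leaving the piston within the velocity support do not reach the wall during the step, so the wall condition is inherited from $\tilde f_-$. For a pair $v$, $2U-v$, the piston condition holds by construction if one of them is at most $-v_*/4$. Otherwise both values equal $c_-$. The incoming traces are those of $\tilde f_\pm$, so (1.4) holds.

*Iteration.* Since $\pi_\pm$ is even and Lipschitz, $|\pi_\pm(2U-v)-\pi_\pm(v)|\lesssim\epsilon_n$. The induction hypothesis follows with $\epsilon_{n+1}=C\epsilon_n$. The constant $C$ does not depend on the Lipschitz norm of $f_\pm$. For small $\epsilon$ we therefore reach time $T+1$, with $|U|\le v_*/8$ and with $f_\pm=c_\pm$ for $|v|\le v_*/2$.

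*Extension across the piston.* Continue $Y$ and the traces $f_\pm(t,Y(t),v)$ to negative times as constants. At points within a small distance $d$ beyond the piston, put $f_\pm=c_\pm$ if $|v|\le v_*/4$. For other $v$, use the trace at the point where the line through $(t,x)$ with velocity $v$ crosses the graph of $Y$. By transversality, this extension solves (1.2) and has a Lipschitz square root.

Condition (R2) now follows from the bounded velocity support. Condition (R3) holds because $f_\pm$ is constant near grazing. Condition (R1) holds after decreasing $d$. ∎

## 8. The hydrodynamic limit

*Proof of Theorem 1.4.* By (1.10) and (6.1), the complement of $E'$ has probability smaller than any fixed power of $1/L$. On $E'$, Proposition 6.3 and (1.9) give
$$\int_0^T|W-U|^2dt\lesssim L^{-2}e^{\sqrt\ell},\qquad \sup_{[0,T]}|W-U|^2\lesssim L^{-1}e^{\sqrt\ell}.$$
Since $y'=w$, $|y(0)|\le1/L$ and $e^{\sqrt\ell}=L^{o(1)}$, this proves (1.5).

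Fix $t$ and $\varphi$. Let $\nu_X$ be the intensity of the particles under $\mathbb Q_t$, given $X$. Its total mass is $O(N)$. By the Laplace formula for Poisson processes, each of
$$\Phi_\pm=\exp\Big(\pm\frac1L\sum_i\varphi(z_i)-\int(e^{\pm\varphi/L}-1)\,d\nu_X\Big)$$
has $\mathbb Q_t$-mean one. On $E'$ we have $\omega<\lambda/8$ throughout $[0,T]$, so Lemma 3.1 applies. Outside a further event of probability $2e^{-L}$,
$$\frac1N\Big|\sum_i\varphi(z_i(t))-\int\varphi\,d\nu_{X(t)}\Big|\lesssim\frac LN\big(S(t)_++L\big)+\frac1L\lesssim L^{-1}e^{\sqrt\ell}.$$
Finally, $N^{-1}\int\varphi\,d\nu_{X(t)}$ differs from the sum of the two integrals in (1.6) by $O(|y(t)|+L^{-3}V)$. This proves (1.6). ∎
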